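# Smooth $\mathbb Q$-homology planes violating the conjectures of tom Dieck–Petrie and Koras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tom Dieck and Petrie conjectured that every smooth $\mathbb Q$-homology plane of log general type comes from a planar arrangement of lines and conics. Koras conjectured that such a surface has at most six automorphisms. We disprove both conjectures. The first fails for infinitely many surfaces. The second fails for a quotient of the square of the affine Fermat cubic, and for a surface with automorphism group $\mathrm{SL}_2(\mathbb F_3)$. We prove, unconditionally, that the latter is the only smooth $\mathbb Q$-homology plane of log general type whose automorphism group has no abelian subgroup of index at most two.

## 1. Introduction

All varieties are complex. A *$\mathbb Q$-homology plane* is a smooth surface $S$ with $H_i(S;\mathbb Q)=0$ for $i>0$. Those which are not of log general type are classified. For the remaining ones, the expected picture is described by the conjectures collected in [Peł, Conjecture 1.1]. We are concerned with two of them.

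**Conjecture 1.1.** Let $S$ be a $\mathbb Q$-homology plane of log general type, with minimal log smooth completion $(X,D)$.

(a) (tom Dieck–Petrie, see [tD92]) Some birational morphism $X\to\mathbb P^2$ maps $D$ onto a union of lines and conics.

(b) (Koras) $\#\operatorname{Aut}(S)\le 6$.

Pełka [Peł] classified the surfaces which satisfy Palka's Negativity Conjecture $\kappa(K_X+\frac12D)=-\infty$, and he verified (a) and (b) for all of them. We show that without this assumption both statements are false. Part (a) fails even if arbitrary completions and birational maps are allowed.

**Theorem 1.2.** There are infinitely many pairwise non-isomorphic $\mathbb Q$-homology planes $S$ of log general type with the following property. For every log smooth completion $(X,D)$ of $S$ and every birational map $X\dashrightarrow\mathbb P^2$, some component of $D$ is mapped onto a curve of degree at least $3$.

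To state the counterexamples to (b), put $\zeta=e^{\pi i/3}$ and $\omega=\zeta^2$. Let $\Phi=\{x^3+y^3=1\}\subseteq\mathbb C^2$, and let $\mu_3^2$ act on $\Phi\times\Phi$ by
$$(\lambda,\mu)\cdot((x,y),(x',y'))=((\lambda x,\mu y),(\lambda\mu x',\lambda\mu^{-1}y')).\tag{1.1}$$
Let $E=\mathbb C/\mathbb Z[\omega]$, and let $\Gamma\subseteq E\times E$ be the union of the elliptic curves $z_1=0$, $z_2=0$, $z_2=z_1$ and $z_2=\zeta z_1$. Define
$$S_F=(\Phi\times\Phi)/\mu_3^2,\qquad S_H=((E\times E)\setminus\Gamma)/\langle\omega\rangle ,$$
where $\omega$ acts by scalar multiplication.

**Theorem 1.3.** The surfaces $S_F$ and $S_H$ are $\mathbb Q$-homology planes of log general type, and
$$\operatorname{Aut}(S_F)\cong\mathbb Z_3\times\mathbb Z_3,\qquad \operatorname{Aut}(S_H)\cong \mathrm{SL}_2(\mathbb F_3).$$
The surface $S_F$ has the property from Theorem 1.2, so it violates both parts of Conjecture 1.1.

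Our main positive result does not assume the Negativity Conjecture.

**Theorem 1.4.** Let $S$ be a $\mathbb Q$-homology plane of log general type. Then either $\operatorname{Aut}(S)$ has an abelian subgroup of index at most $2$, or $S\cong S_H$.

**Corollary 1.5.** The automorphism group of a $\mathbb Q$-homology plane of log general type is solvable and has no subgroup isomorphic to the alternating group $\mathfrak A_4$.

Pełka's theorem reduces Theorem 1.4 to the case where $K_X+\frac12D$ is pseudoeffective. In that case we obtain numerical restrictions on the minimal model of $(X,\frac12D)$, and compare them with the orbits of a tetrahedral group acting on $D$. Only one boundary graph survives.

**Remark 1.6.** Two questions are left open. First, all our examples have nonzero $H_1(S;\mathbb Z)$, so they do not decide Conjecture 1.1 for integral homology planes, the form in which it is stated in [Agu]. Second, we do not prove that $24$ is the largest possible order of $\operatorname{Aut}(S)$, because Theorem 1.4 does not bound the abelian subgroup.

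Section 2 fixes notation, and Section 3 studies the minimal model of $(X,\frac12D)$. Theorems 1.2 and 1.3 are proved in Section 4, and Section 5 relates them to earlier work. Theorem 1.4 is proved in Section 6.

## 2. Preliminaries

### 2.1. Divisors on surfaces

Let $D$ be a connected reduced divisor on a smooth projective surface. For a component $T$ put $\beta(T)=T\cdot(D-T)$. We call $T$ a *tip* if $\beta(T)=1$, and *branching* if $\beta(T)\ge3$. If $T\cong\mathbb P^1$, adjunction gives
$$(2K+D)\cdot T=\beta(T)-T^2-4.\tag{2.1}$$

A *twig* is a chain $T=T_1+\dots+T_r$ of smooth rational components with $\beta(T_1)=1$ and $\beta(T_i)=2$ for $i>1$. We write $T=[b_1,\dots,b_r]$, where $b_i=-T_i^2$. It is a *$(-2)$-twig* if all $b_i$ equal $2$.

Assume that all $b_i\ge2$. Let $d(T)=\det(-T_i\cdot T_j)$, and put
$$\operatorname{ind}T=\frac{d(T-T_1)}{d(T)},\qquad \operatorname{ind}T^t=\frac{d(T-T_r)}{d(T)} .$$
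Both numbers are at most $\frac r{r+1}$. We have $\operatorname{ind}T\ge 1/b_1$, and $\operatorname{ind}T\ge\frac j{j+1}$ if $T$ begins with $j$ curves of self-intersection $-2$.

The *bark* $\operatorname{Bk}T$ is the $\mathbb Q$-divisor supported on $T$ with $\operatorname{Bk}T\cdot T_1=-1$ and $\operatorname{Bk}T\cdot T_i=0$ for $i>1$. Its coefficients lie in $(0,1)$. The first is $\operatorname{ind}T$ and the last is $1/d(T)$. We define $\operatorname{Bk}D$ and $\operatorname{ind}D$ by summing over the maximal twigs of $D$.

### 2.2. Log smooth completions

A $\mathbb Q$-homology plane is affine [Fuj] and rational [GP]. The complement of an snc divisor $D\subseteq X$ is a $\mathbb Q$-homology plane if and only if $X$ is rational, $D$ is a rational tree, and the components of $D$ form a basis of $\mathrm{NS}_{\mathbb Q}(X)$. The order of $H_1(X\setminus D;\mathbb Z)$ is then the index of their span in $\mathrm{NS}(X)$; see [Peł, Lemma 3.3, Remark 3.4].

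A smooth surface of log general type has a finite automorphism group [Iit, Theorem 11.12]. Its minimal log smooth completion is unique [Peł, Lemma 2.1]. Hence this completion is dominated by every other one, and all automorphisms extend to it. Finally, a $\mathbb Q$-homology plane of log general type contains no topologically contractible curve [GM].

### 2.3. The Bogomolov–Miyaoka–Yau inequality

**Lemma 2.1.** Let $U$ be a smooth affine rational surface of log general type, with $e_{\rm top}(U)=1$ and without contractible curves. Let $(X,D)$ be its minimal log smooth completion, and assume that the components of $D$ are rational. Put $n=p_a(D)$ and
$$p=\chi(\mathcal O_X(2K_X+D))=K_X\cdot(K_X+D)+n .$$

(a) The divisor $P=K_X+D-\operatorname{Bk}D$ is nef and big, and $P^2=p+n-2+\operatorname{ind}D$.

(b) $0\le p\le h^0(\mathcal T_X(-\log D)\otimes\mathcal O_X(2K_X+D))$.

(c) $p+n+\operatorname{ind}D<5$.

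*Proof.* (a) Since $U$ contains no affine line, $P$ is the positive part of $K_X+D$; see [Fuj, §6] or [Miy, II.3]. The formula follows from $(K_X+D)\cdot D=2n-2$.

(b) We have $\lceil P\rceil=K_X+D$, so $p=h^0(2K_X+D)\ge0$ by Kawamata–Viehweg vanishing. Riemann–Roch gives $\chi(\mathcal T_X(-\log D))=p+1-e_{\rm top}(U)=p$. As $\operatorname{Aut}(U)$ is finite, $h^0(\mathcal T_X(-\log D))=0$. Hence $h^2(\mathcal T_X(-\log D))\ge p$, and we apply Serre duality.

(c) Since $D$ supports an ample divisor, it has a component $C$ with $P\cdot C>0$. Contract the maximal twigs and give $C$ the coefficient $1-\varepsilon$, for a small rational $\varepsilon>0$. The resulting pair is log canonical, its log canonical divisor is big, and its orbifold Euler number is $1-\varepsilon P\cdot C$. For such a pair, the square of the log canonical divisor is at most three times the orbifold Euler number [Lan, Theorem 0.1]. Thus
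$$P^2-2\varepsilon P\cdot C+O(\varepsilon^2)\le3-3\varepsilon P\cdot C .$$
So $P^2<3$, and (c) follows from (a). ∎

## 3. Almost minimal models

In this section $S$ is a $\mathbb Q$-homology plane of log general type, and $(X,D)$ is its minimal log smooth completion. We assume that $K_X+\frac12D$ is pseudoeffective.

The first lemma is a case of Palka's theory [Pal19, Pal24]. We include a proof because we need its equivariant form.

**Lemma 3.1.** There is an $\operatorname{Aut}(S)$-equivariant birational morphism $\psi\colon X\to Z$ onto a smooth surface with the following properties. Put $B=\psi_*D$, and let $\Delta$ be the sum of the maximal $(-2)$-twigs of $B$.

(a) The divisor $m=2K_Z+B-\operatorname{Bk}\Delta$ is nef.

(b) All singular points of $B$ have multiplicity two.

(c) The curves contracted by $\psi$ and not contained in $D$ meet $S$ in disjoint curves isomorphic to $\mathbb C^*$. Their complement in $S$ is $Z\setminus B$.

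*Proof.* Run the minimal model program for $K_X+\frac12D$. It contracts exactly the support of the negative part of this divisor, so its outcome is equivariant. We take for $Z$ the minimal resolution of the outcome.

Let $Y$ be any surface of the run, let $Z_Y$ be its minimal resolution, and write $B$ for the image of $D$ on $Z_Y$. Every nontrivial fiber of $X\to Y$ meets the uncontracted part of $D$, because $S$ is affine and $D$ is connected and not negative definite.

For a divisor exceptional over $Y$, let $c$ be its coefficient in the crepant pullback of the log canonical divisor. The pair $(X,\frac12D)$ is canonical, and discrepancies increase along the run. Hence $c<\frac12$, and $c\le0$ unless the divisor is a component of $D$.

The exceptional curves $V_j$ of $Z_Y\to Y$ have $c_j>0$, since the singular points of $Y$ lie on the boundary. So they are components of $B$. The divisor $N=\sum(1-2c_j)V_j$ has positive coefficients and satisfies $N\cdot V_j=(2K+B)\cdot V_j$.

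Let $\Delta_Y$ be the union of all $(-2)$-twigs of $B$ contained in $\sum V_j$. We claim that $(N-\operatorname{Bk}\Delta_Y)\cdot V_j\ge0$ for all $j$. For $V_j\subseteq\Delta_Y$ this number is zero. Otherwise, suppose that $V_j$ meets $t$ connected components of $\Delta_Y$. By (2.1), the number is at least $\beta(V_j)-V_j^2-4-t/2$. We have $\beta(V_j)\ge t+1$. If $V_j^2=-2$ and $t\le1$, then $\beta(V_j)\ge t+2$ by the definition of $\Delta_Y$. The claim follows.

By negative definiteness, $N\le\operatorname{Bk}\Delta_Y$. Hence $\sum V_j=\Delta_Y$ and $N=\operatorname{Bk}\Delta_Y$. At the end of the run, $2K+B-\operatorname{Bk}\Delta_Y$ is nef. This forces $\Delta_Y=\Delta$ and proves (a).

Blowing up a point of $B\setminus\Delta$ of multiplicity at least three would give a divisor with $c\ge\frac12$. This proves (b).

For (c), suppose that the step starting at $Y$ contracts a curve $A\not\subseteq B$. On $Z_Y$ the divisor $A+\Delta_Y$ is negative definite, and $A\cdot(2K+B-\operatorname{Bk}\Delta_Y)<0$. So $A$ is a $(-1)$-curve with $A\cdot\Delta_Y\le1$, and therefore $A\cdot B\le2$. Since $S$ contains no complete or contractible curve, $A\setminus B\cong\mathbb C^*$ and this curve is closed in $S$. Induction gives (c). ∎

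Let $n$ be the number of curves in (c), and put $U=Z\setminus B$. Then $U$ satisfies the assumptions of Lemma 2.1. Let $(X',D')$ be the minimal log resolution of $(Z,B)$. Each removed curve adds one cycle to the boundary, so $p_a(D')=n$.

By (b), every blowup in $X'\to Z$ is centered at a point of multiplicity two or three of the reduced boundary. It changes $2K+B$ into its pullback, plus the exceptional curve if the multiplicity is two. Such a change preserves $\chi(2K+B)$. Together with (a) and (2.1), it also shows that no proper transform becomes a non-branching $(-1)$-curve. Thus $(X',D')$ is the minimal log smooth completion of $U$.

Let $p$ be the number from Lemma 2.1 for $U$. Put
$$g=p_a(B),\qquad k=K_Z\cdot m,\qquad s=\sum\frac r{r+1},$$
where $r$ runs over the lengths of the maximal $(-2)$-twigs of $B$. Then $g\ge n$ and $s\le\operatorname{ind}D'$.

**Lemma 3.2.**

(a) The number $k$ is an integer, and
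$$m^2=2p-2+s+k,\qquad m\cdot B=2p-2+s-k,\qquad K_Z^2=k-p+g .$$

(b) If $m^2>0$, then $k\ge-p$. Moreover, $k<0$ or $k<p-g$.

(c) If $m^2=0$, then $s>0$. If in addition $m\not\equiv0$, then $m\equiv(p-1+\frac s2)F$, where $F$ is a fiber of a $\mathbb P^1$-fibration and $F\cdot B=4$.

*Proof.* (a) We have $p=\chi(2K_Z+B)=K_Z\cdot(K_Z+B)+g$ and $k=K_Z\cdot(2K_Z+B)$. This gives the formula for $K_Z^2$. Since $(K_Z+B)\cdot\operatorname{Bk}\Delta=-s$, we get $m\cdot(K_Z+B)=2p-2+s$. The remaining formulas follow because $m\cdot\operatorname{Bk}\Delta=0$.

(b) Kawamata–Viehweg vanishing for $K_Z+\lceil m\rceil=3K_Z+B$ gives $0\le\chi(3K_Z+B)=p+k$.

Suppose that $k\ge0$ and $K_Z^2\ge0$. As $Z$ is rational, $-K_Z$ is effective by Riemann–Roch, so $k=0$. The Hodge index theorem then gives $K_Z\equiv0$, which is absurd. So $k\ge0$ implies $k-p+g=K_Z^2<0$.

(c) Assume that $m\not\equiv0$. Then $m\cdot B>0$, since $B$ supports an ample divisor. Hence $k=-(2p-2+s)<0$. By log abundance, $m$ is semiample. The fibration it defines has a general fiber $F$ with $K_Z\cdot F<0$, so $F\cong\mathbb P^1$. The formulas for $m$ and $F\cdot B$ follow.

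Suppose now that $s=0$. Then either $p=1$ and $2K_Z+B\sim0$, or $p>1$ and $2K_Z+B\sim(p-1)F$. By Lemma 2.1(b) and the Hartogs theorem, $\mathcal T_Z(-\log B)\otimes\mathcal O_Z(2K_Z+B)$ has at least $p$ independent sections.

If $p>1$, its restriction to a general fiber is an extension of $\mathcal O$ by $\mathcal O(-2)$, so the space of sections of this restriction has dimension at most one. Hence some nonzero section vanishes on $p-1$ general fibers. In both cases we obtain a nonzero vector field on $Z$ tangent to $B$. This contradicts the finiteness of $\operatorname{Aut}(U)$. ∎

## 4. Construction of the surfaces

### 4.1. A bound on planar degrees

We use the following form of the classical Noether–Fano argument.

**Lemma 4.1.** Let $R$ be a reduced curve with at most nodes on a smooth rational surface $Y$. Assume that $rK_Y+R\equiv0$ for some $r\ge2$. Then $\deg\varphi_*R\ge3r$ for every birational map $\varphi\colon Y\dashrightarrow\mathbb P^2$.

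*Proof.* Resolve $\varphi$ by blowups $W\to Y$, and let $R_W$ be the proper transform of $R$. At each center, the proper transform of $R$ has multiplicity at most $2\le r$. So $rK_W+R_W$ is numerically equivalent to an effective divisor. Now intersect with the pullback of a line. ∎

### 4.2. Proof of Theorem 1.2

Let $X_0$ be the rational elliptic surface $y^2=x^3-3x+t$, with zero section $O$. It has nodal fibers $F_\pm$ at $t=\pm2$ and a fiber $F_\infty$ of type $\mathrm{II}^*$. The section $O$ and the components of $F_\infty$ form a basis of $\mathrm{NS}(X_0)$, and
$$2K_{X_0}+F_++F_-\sim0 .$$

Fix $a\ge2$. Blow up the node of $F_\pm$. Then blow up $a-2$ more times, always at the point where the latest exceptional curve meets the proper transform of a fixed local branch of $F_\pm$.

Call the resulting surface $X$, the exceptional curves $V_1^\pm,\dots,V_{a-1}^\pm$, and the proper transforms $\tilde F_\pm$. The curve $V_j^\pm$ has multiplicity $j+1$ in its fiber and discrepancy $j$. Put
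$$D=O+(F_\infty)_{\rm red}+\tilde F_++\tilde F_-+\sum_{j\le a-2}(V_j^++V_j^-).$$

This is a rational tree, and its only $(-1)$-curve $O$ is branching. It has $2a+8=\rho(X)$ components. The relations $F_\infty\sim\tilde F_\pm+\sum_j(j+1)V_j^\pm$ show that they span a sublattice of index $a^2$. Thus $S_a=X\setminus D$ is a $\mathbb Q$-homology plane with $\#H_1(S_a;\mathbb Z)=a^2$.

We have
$$2K_X+\tilde F_++\tilde F_-\sim\sum_j(j-1)(V_j^++V_j^-).$$
So $2K_X+D$ is linearly equivalent to an effective divisor containing $O+(F_\infty)_{\rm red}$. The latter is big, because $O+F_\infty$ is nef with square $1$. Hence $S_a$ is of log general type.

The completion $(X,D)$ is minimal, so $\tilde F_+$ and $\tilde F_-$ appear in the boundary of every log smooth completion. By Lemma 4.1, their images under any birational map to $\mathbb P^2$ have total degree at least $6$. So one of them has degree at least $3$. ∎

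### 4.3. The surface $S_F$

An element $(\lambda,\mu)$ has a fixed point on the first factor of $\Phi\times\Phi$ only if $\lambda=1$ or $\mu=1$. It has one on the second factor only if $\mu=\lambda^{\pm1}$. So the action (1.1) is free, and $S_F$ is smooth, affine and of log general type.

Since $e_{\rm top}(\Phi)=-3$, we have $e_{\rm top}(S_F)=1$. The quotient of each factor is $\mathbb C^1$, so $b_1(S_F)=0$. Thus $S_F$ is a $\mathbb Q$-homology plane. The group $(\mu_3^2\times\mu_3^2)/\mu_3^2\cong\mathbb Z_3^2$ acts on it faithfully.

Let $\bar\Phi$ be the projective Fermat cubic, and put $Y=(\bar\Phi\times\bar\Phi)/\mu_3^2$. The element $(\lambda,\mu)$ multiplies the holomorphic forms of the two factors by $\lambda\mu$ and $\lambda^2$. It acts on a factor by a translation exactly when the corresponding multiplier is $1$.

Hence the only nontrivial elements with fixed points on $\bar\Phi\times\bar\Phi$ are $(\lambda,\lambda)$ and $(\lambda,1)$ with $\lambda\ne1$. Each has nine fixed points, with weights $(\lambda^2,\lambda^2)$ and $(\lambda,\lambda^2)$ respectively. Therefore $K_Y\equiv0$, and $Y$ has three singular points of type $\frac13(1,1)$ and three of type $\mathrm A_2$.

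The complement of $S_F$ in $Y$ consists of two rational curves $D_1,D_2$, the images of the points at infinity of the first and of the second factor. They meet once, transversally, at a smooth point of $Y$. The curve $D_1$ contains the three points of type $\frac13(1,1)$, and $D_2$ contains the other three. At each of these points the curve is the image of a coordinate axis.

So the minimal resolution $X$ of $Y$ is the minimal log smooth completion of $S_F$. Its boundary consists of $D_1$ with three twigs $T_i=[3]$, and of $D_2$ with three twigs $[2,2]$. Moreover,
$$3K_X+T_1+T_2+T_3\equiv0 .$$
By Lemma 4.1, the images of the $T_i$ under any birational map to $\mathbb P^2$ have total degree at least $9$. Thus $S_F$ has the property from Theorem 1.2.

The finite group $\operatorname{Aut}(S_F)$ preserves each $D_i$ and fixes their common point, so it embeds in $\operatorname{Aut}(D_1)\times\operatorname{Aut}(D_2)$. Its image in $\operatorname{Aut}(D_i)$ is cyclic, fixes one point, and preserves a set of three other points. That image has order at most $3$. Hence $\operatorname{Aut}(S_F)\cong\mathbb Z_3^2$.

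### 4.4. The surface $S_H$

Put $A=E\times E$. Since $\zeta$ and $1-\zeta$ are units, the four components of $\Gamma$ meet only at the origin, pairwise transversally. Thus $e_{\rm top}(A\setminus\Gamma)=3$.

The fixed points of $\omega$ form a plane over $\mathbb Z[\omega]/(1-\omega)=\mathbb F_3$. The components of $\Gamma$ cut out the four lines through the origin of this plane. So $\omega$ acts freely on $A\setminus\Gamma$, and $S_H$ is smooth with $e_{\rm top}(S_H)=1$.

The surface $S_H$ is affine because $\Gamma$ is ample. It is of log general type because $A\setminus\Gamma\subseteq(E\setminus\{0\})^2$. The components of $\Gamma$ have a nondegenerate intersection matrix, so $H^1(A\setminus\Gamma;\mathbb Q)=H^1(A;\mathbb Q)$. This space has no $\omega$-invariants. Hence $S_H$ is a $\mathbb Q$-homology plane.

Blow up the nine fixed points and divide by $\omega$. This gives the minimal log smooth completion $(X,D)$ of $S_H$, and the boundary has the following graph.

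> **(H)** A $(-3)$-curve $C$ meets four $(-1)$-curves $L_1,\dots,L_4$. Each $L_i$ meets two further $(-3)$-curves, which are tips of $D$.

An automorphism of $(X,D)$ preserves $C$ and the sum of the nine $(-3)$-curves. It lifts to the triple cover branched along that sum, which is unique since $\operatorname{Pic}X$ is torsion free. Therefore $\operatorname{Aut}(S_H)=\Lambda/\langle\omega\rangle$, where $\Lambda\subseteq\mathrm{GL}_2(\mathbb Z[\omega])$ is the stabilizer of $\Gamma$.

The group $\Lambda$ permutes the slopes $0,\infty,1,\zeta$, and the kernel of this action consists of the six scalar units. The stabilizer of this quadruple in $\mathrm{PGL}_2(\mathbb C)$ is $\mathfrak A_4$. It is generated by $z\mapsto1/(1-z)$ and $z\mapsto\zeta/z$, and both maps come from $\Lambda$. Thus $\#\Lambda=72$.

Reduction modulo $1-\omega$ keeps the four slopes distinct, so its kernel on $\Lambda$ is $\langle\omega\rangle$. Its image is the preimage of $\mathfrak A_4\subseteq\mathrm{PGL}_2(\mathbb F_3)$, which is $\mathrm{SL}_2(\mathbb F_3)$. This completes the proof of Theorem 1.3. ∎

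## 5. Comparison with results in the literature

Tom Dieck [tD90] constructed integral homology planes of log general type with automorphisms of orders $2$ and $3$. For integral homology planes of log general type, $\operatorname{Aut}(S)$ is always cyclic [GKMR]. Under the Negativity Conjecture it embeds in $\mathfrak S_3$ [Peł, Corollary 1.8].

The surface $S_F$ is an affine analogue of Beauville's quotient of the square of the Fermat quintic [Bea]. It is uniformized by the bidisk, so it is Kobayashi hyperbolic and contains no curve isomorphic to $\mathbb C^*$.

The configuration $\Gamma$ is the one used by Hirzebruch [Hir] to construct ball quotients. The completion of $S_H$ is known to be the blowup of $\mathbb P^2$ at the twelve triple points of the dual Hesse arrangement. Palka [Pal10] obtained from the same arrangement a singular $\mathbb Q$-acyclic surface of Kodaira dimension zero.

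The surfaces $S_a$ are obtained by expansions in the sense of [Peł], performed on an elliptic surface instead of a line-conic arrangement. By Pełka's theorem, all our examples must violate the Negativity Conjecture. They also fail the Flenner–Zaidenberg equality $K_X\cdot(K_X+D)=0$ of [FZ]. Indeed, this number is $1$ for $S_F$, is $2$ for $S_H$, and is positive for $S_a$.

Lemma 2.1 adapts computations of [FZ] and [Pal19]; the idea of using the inequality in part (c) on an almost minimal model of $(X,\frac12D)$ is Palka's.

## 6. Proof of Theorem 1.4

Assume that $\operatorname{Aut}(S)$ has no abelian subgroup of index at most $2$. By [Peł, Corollary 1.8], $K_X+\frac12D$ is then pseudoeffective. We use the notation of Section 3.

### 6.1. A tetrahedral action on the boundary

A finite group fixing a point of $X$ and preserving a smooth curve through it is abelian, since it acts faithfully and reducibly on the tangent plane. So $\operatorname{Aut}(S)$ fixes no edge of the tree $D$, and hence it preserves a component $C$.

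For the same reason, its image in $\operatorname{Aut}(C)$ is neither cyclic nor dihedral. So this image contains $\mathfrak A_4$. Let $G\subseteq\operatorname{Aut}(S)$ be the preimage of $\mathfrak A_4$. The orbits of $G$ on $C$ have $4$, $6$ or $12$ points.

Call the connected components of $D-C$ *branches*. There is at least one, since otherwise $X=\mathbb P^2$ and $D$ is a line or a conic. Any $G$-orbit of curves or points lying in the branches has size divisible by $4$ or by $6$. In particular, $\beta(C)\ge4$.

Each branch is disjoint from one of its translates, and the components of $D$ are numerically independent. By the Hodge index theorem, the branches are negative definite. Let $\gamma>0$ be the square of the projection of $C$ to their orthogonal complement, which has rank one. For any class $L$ orthogonal to all branches,
$$L^2=(L\cdot C)^2/\gamma.\tag{6.1}$$
If all branches are twigs $\Theta_i$, then $\gamma=C^2+\sum\operatorname{ind}\Theta_i^t$.

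**Lemma 6.1.** We have $n=0$.

*Proof.* Suppose that $n>0$. Each curve from Lemma 3.1(c) has two places at infinity. So its stabilizer in $G$ has a subgroup of index at most $2$ which fixes a point of $D$, and hence a point of $C$. The image of the stabilizer in $\mathfrak A_4$ therefore has order at most $4$. Consequently $n\ge3$.

Lemma 2.1(c) gives $p+s<2$. Since $2(2p-2+s)=m^2+m\cdot B\ge0$, we get $p=1$ and $s<1$. Now $s+k=m^2\ge0$ forces $k\ge0$.

If $m^2>0$, then Lemma 3.2(b) gives $k<1-g\le-2$, a contradiction. If $m^2=0$, then $s=0$, contrary to Lemma 3.2(c). ∎

Thus $X'=X$, and $\psi$ is the minimal log resolution of $B$. Lemma 2.1(c) becomes
$$p+\operatorname{ind}D<5.\tag{6.2}$$

Apart from nodes, which are not blown up, $B$ may have *cusps* $y^2=x^{2j+1}$ and *tacnodes* $y^2=x^{2j+2}$, with $j\ge1$. Each of them contributes $j$ to $g$. Over a cusp, $D$ has two maximal twigs, $[2]$ and $[2,\dots,2,3]$, which contribute at least $\frac56$ to $\operatorname{ind}D$. Over a tacnode it has a maximal twig $[2,\dots,2]$, which contributes at least $\frac12$.

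All exceptional curves of $\psi$ have $\beta\le3$, so they lie in the branches. The twigs in $\Delta$ also lie in the branches, so
$$s=0\quad\text{or}\quad s\ge2 .$$

Define the *weight* of a branch as the number of its components not contracted by $\psi$, plus the sum of the numbers $j$ over the cusps and tacnodes resolved in it. Every weight is positive. Since $B$ has $\rho(Z)=10-K_Z^2$ components, Lemma 3.2(a) shows that the total weight is
$$w=\rho(Z)-1+g=9+p-k.\tag{6.3}$$
The number $w$ is even, being a sum of sizes of orbits.

We write $m$ also for its pullback to $X$.

### 6.2. Case $m^2=0$

We show that this case does not occur. By Lemma 3.2, $s\ge2$ and $k=2-2p-s$. So $s$ is an integer and $w=7+3p+s$.

If $m\equiv0$, then $k=0$, so $(p,s)=(0,2)$ and $w=9$ is odd. Hence $m\equiv(p-1+\frac s2)F\not\equiv0$.

By (6.1), $m$ is not orthogonal to all branches. So some orbit of components of $B-C$ is horizontal. As $F\cdot B=4$, this orbit consists of four sections lying in four different branches, and $C$ is vertical.

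In particular, the image of $C$ on $Z$ is smooth, so no branch is entirely contracted by $\psi$. Computing on $Z$, we have $C^2\le0$ and
$$0=m\cdot C=-C^2-4+C\cdot(B-C-\operatorname{Bk}\Delta).$$
Each of the four branches above contributes at least $1$ to the last term. Any other branch would contribute at least $\frac12$. So there are no other branches, and $4$ divides $7+3p+s$.

By (6.2), $p+s<5$, which leaves only $(p,s)=(1,2)$. Then $m\equiv F$, and each branch contains exactly one connected component of $\Delta$, of type $[2]$. The component of $B$ adjacent to it has $m$-degree in $\frac12+\mathbb Z$. This contradicts $m\equiv F$.

### 6.3. Case $m^2>0$

By (6.3), $p-k$ is odd. Lemma 3.2(b) therefore gives $-p<k<p$. Thus $1\le p\le4$, and
$$10\le w\le8+2p,\qquad m\cdot B=p+w-11+s.\tag{6.4}$$
All components of $B$ have nonnegative $m$-degree. So $m\cdot B$ bounds the sum of the $m$-degrees of any set of them.

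**Step 1: $X=Z$.** Otherwise $g\ge4$ and $\operatorname{ind}D\ge2$. Lemma 3.2(b) gives $k<0$, so $p\ge2$. By (6.2) we get $p=2$, $k=-1$ and $\operatorname{ind}D<3$.

It follows that $B$ has no cusps and exactly four tacnodes, and that $s=0$. Hence $m\cdot B=3$.

A branch in which a tacnode is resolved has a second tip $T$, which is not contracted. Put $b=-T^2$, computed on $X$. From $2+4/b\le\operatorname{ind}D<3$ we get $b\ge5$. Now $m\cdot T$ equals $b-4$ if the image of $T$ passes through the tacnode, and $b-3$ otherwise. Summing over the orbit of $T$ gives $m\cdot B\ge4$, a contradiction.

From now on $B=D$, and the weight of a branch is the number of its components. A tip $T$ with $T^2=-b\le-3$ has $m\cdot T=b-3$.

**Step 2: $w\ge12$.** Suppose that $w=10$. Then $D$ has four branches $[a]$ and six branches $[b]$, and $m\cdot D=p-1+s$.

- If $a,b\ge3$, then $m\cdot D\le3$, so $a=b=3$. Then (6.2) gives $p=1$. Thus $m\cdot D=0$, which is impossible since $m$ is big.
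- If $a=2$ and $b\ge3$, then $s=2$ and $p\le2$. Again $m\cdot D\le3$, so $b=3$. Then $\operatorname{ind}D=4$, contrary to (6.2).
- If $b=2$, then (6.2) gives $p=1$ and $a\ge5$. Then $m\cdot D=3<4(a-3)$, a contradiction.

By (6.4), it follows that $p\ge2$, so $\operatorname{ind}D<3$. Let $\tau$ be the number of tips of $D$. It is even and at least $4$.

**Step 3: $\tau\ge6$.** Suppose that $\tau=4$. Then $D$ has four branches, all twigs of the same type $\Theta$, with $w/4$ components each. So $w\in\{12,16\}$.

Put $c=-C^2$. By (2.1), $0\le m\cdot C\le c$. The Hodge index theorem excludes $m\cdot C=C^2=0$, so $c\ge1$. The inequality $\gamma=4\operatorname{ind}\Theta^t-c>0$ gives $c\le3$, and $c\le2$ if $w=12$. Moreover,
$$p+w-11=m\cdot D-s=(2K_X+D)\cdot D=c+4(K_X\cdot\Theta-1).$$
Hence $c\equiv p+1\pmod4$. If $w=12$, this forces $p=4$. If $w=16$, then $p=4$ by (6.4). In both cases $c=1$ and $K_X\cdot\Theta=w/4-1\le3$.

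By (6.2), $\operatorname{ind}\Theta<\frac14$, so the tip of $\Theta$ has self-intersection at most $-5$. Therefore $w=16$ and $\Theta=[5,2,2,2]$.

For the divisor $P$ of Lemma 2.1 we now have $P\cdot C=\frac{30}{17}$, and $\gamma=\frac{35}{17}$. Formula (6.1) gives $P^2=\frac{180}{119}$. But Lemma 2.1(a) gives $P^2=\frac{50}{17}$, a contradiction.

**Step 4: $s=0$.** Suppose that $s\ge2$. Then $p=2$, $w=12$ and $m\cdot D=3+s<6$. Since $\tau\ge6$ and $\operatorname{ind}D<3$, some tip has self-intersection $-b\le-3$. Its orbit gives $2+4/b<3$, so $b\ge5$. Then $m\cdot D\ge8$, a contradiction.

**Step 5: $p=2$.** Let $-b_1,\dots,-b_\tau$ be the self-intersections of the tips. By (6.2) and (6.4),
$$\sum(b_i-3)\le m\cdot D\le3p-3,\qquad\sum\frac1{b_i}<5-p .$$
The Cauchy–Schwarz inequality gives $\tau^2<3(\tau+p-1)(5-p)$.

For $p=4$ this contradicts $\tau\ge6$. For $p=3$ it gives $\tau=6$, so the branches form a single orbit of six twigs. Then $6\mid w$, so $w=12$ and $m\cdot D=4$. This forces all $b_i=3$, so $\operatorname{ind}D\ge2$, contrary to (6.2).

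**Step 6: $D$ has the graph (H).** We now have $p=2$, $w=12$, $k=-1$ and $s=0$. So $m\cdot D=3$ and $m^2=1$.

The divisor $m$ is integral and nef, and every orbit of components of $D-C$ has at least four elements. Hence $m$ is orthogonal to all branches, and $m\cdot C=3$. Formula (6.1) gives $\gamma=9$.

By (2.1), $C^2=\beta(C)-7$, and $T^2=\beta(T)-4$ for every other component $T$. All tips are therefore $(-3)$-curves, and $\operatorname{ind}D<3$ gives $\tau\in\{6,8\}$. Since $w=12$, there are three possibilities.

| Branches | $C^2$ | $\gamma$ |
|---|---|---|
| six twigs $[3,2]$ | $-1$ | $13/5$ |
| four twigs $[3]$ and four twigs $[3,2]$ | $1$ | $71/15$ |
| four $(-1)$-curves, each meeting two tips $[3]$ | $-3$ | $9$ |

Only the last one has $\gamma=9$, and it is the graph (H).

### 6.4. Uniqueness

Let $R$ be the sum of the nine $(-3)$-curves of $D$. They are pairwise disjoint. The divisor $3K_X+R$ is orthogonal to all components of $D$, so $R\sim-3K_X$.

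Let $\tilde X\to X$ be the corresponding triple cover branched along $R$. The reduced preimage of $R$ consists of nine $(-1)$-curves, and it is a canonical divisor of $\tilde X$. Contracting these curves gives a surface $A$ with $K_A\sim0$. Since $e_{\rm top}(X)=15$, we have
$$e_{\rm top}(A)=3\cdot15-2\cdot18-9=0 .$$
So $A$ is an abelian surface.

Take the point coming from $C$ as the origin. The deck group fixes the exceptional curve over it pointwise, so it acts on $A$ by the scalars $\langle\omega\rangle$.

Each $L_i$ meets $R$ in three points, so it yields a smooth elliptic curve $\Gamma_i\subseteq A$ through the origin. These curves are $\omega$-invariant, hence isomorphic to $E$. By (H), any two of them meet only at the origin, transversally.

Thus $A=\Gamma_1\times\Gamma_2$, and $\Gamma_3$ is the graph of an isomorphism. We may therefore assume that $A=E\times E$ and that $\Gamma_3$ is the diagonal. Then $\Gamma_4$ is the graph of a unit $u\in\mathbb Z[\omega]$ such that $1-u$ is also a unit. So $u=\zeta^{\pm1}$, and exchanging the factors if necessary we get $u=\zeta$.

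All nine contracted curves map to points of $\bigcup\Gamma_i$. Hence $S=(A\setminus\Gamma)/\langle\omega\rangle=S_H$. This proves Theorem 1.4. ∎

*Proof of Corollary 1.5.* A group with an abelian subgroup of index at most $2$ is solvable, and each of its subgroups has the same property. The group $\mathfrak A_4$ does not have this property. The group $\mathrm{SL}_2(\mathbb F_3)$ is solvable and has a unique involution, so it does not contain $\mathfrak A_4$ either. ∎

## References

- **[Agu]** R. Aguilar Aguilar, *Around homology planes: old and new*, arXiv:2401.06058.
- **[Bea]** A. Beauville, *Surfaces algébriques complexes*, Astérisque 54 (1978).
- **[tD90]** T. tom Dieck, *Symmetric homology planes*, Math. Ann. 286 (1990).
- **[tD92]** T. tom Dieck, *Optimal rational curves and homotopy planes*, Bol. Soc. Mat. Mexicana 37 (1992).
- **[FZ]** H. Flenner, M. Zaidenberg, *$\mathbb Q$-acyclic surfaces and their deformations*, Contemp. Math. 162 (1994), 143–208.
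- **[Fuj]** T. Fujita, *On the topology of non-complete algebraic surfaces*, J. Fac. Sci. Univ. Tokyo 29 (1982), 503–566.
- **[GKMR]** R. V. Gurjar, M. Koras, M. Miyanishi, P. Russell, *A homology plane of general type can have at most a cyclic quotient singularity*, arXiv:1012.4120.
- **[GM]** R. V. Gurjar, M. Miyanishi, *Affine lines on logarithmic $\mathbb Q$-homology planes*, Math. Ann. 294 (1992).
- **[GP]** R. V. Gurjar, C. R. Pradeep, *$\mathbb Q$-homology planes are rational. III*, Osaka J. Math. 36 (1999).
- **[Hir]** F. Hirzebruch, *Chern numbers of algebraic surfaces: an example*, Math. Ann. 266 (1984).
- **[Iit]** S. Iitaka, *Algebraic Geometry*, Graduate Texts in Mathematics 76, Springer, 1982.
- **[Lan]** A. Langer, *Logarithmic orbifold Euler numbers of surfaces with applications*, Proc. London Math. Soc. 86 (2003).
- **[Miy]** M. Miyanishi, *Open Algebraic Surfaces*, CRM Monograph Series 12, AMS, 2001.
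- **[Pal10]** K. Palka, *Recent progress in the geometry of $\mathbb Q$-acyclic surfaces*, arXiv:1003.2395.
- **[Pal19]** K. Palka, *Cuspidal curves, minimal models and Zaidenberg's finiteness conjecture*, J. Reine Angew. Math. 747 (2019).
- **[Pal24]** K. Palka, *Almost minimal models of log surfaces*, arXiv:2402.07187.
- **[Peł]** T. Pełka, *Smooth $\mathbb Q$-homology planes satisfying the Negativity Conjecture*, arXiv:2111.09778.
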